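# The Functorial Lift from $F_4$ to $E_6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In [GST] triality was used to lift the discrete automorphic representations of $G_2$ to groups of type $D_4$. We treat the other exceptional group fixed by a diagram automorphism. Part 1 proves that every automorphic representation of a group of type $F_4$ over a number field has a weak functorial lift to an inner form of split $E_6$. There is no local hypothesis and no assumption of genericity. Part 2 applies this to the standard $L$-function of $F_4$.

## 1. Introduction

In [GS15] and [Seg16] the standard $L$-function of an arbitrary cuspidal representation of $G_2$ was studied through the embedding of $G_2$ in quasi-split forms of $Spin_8$. A functorial counterpart of this embedding was obtained by Gan, Shin and Takanashi [GST, Theorem B], following [Gan25]. The group $F_4$ sits in $E_6$ as $G_2$ sits in $Spin_8$. Like $G_2$, it occurs in no proper Levi subgroup of a simple group, so the method of [Lan71] does not reach its $L$-functions. Here we prove functoriality for $F_4\subset E_6$.

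More precisely, let $G$ be the split adjoint group of type $E_6$ over a number field $F$, and let $\theta$ be its pinned involution. Then $\hat G^\theta=F_4(\mathbb C)$. By a *component* of $KG$ we mean a twist of $G$ by a class in $H^1(F,G_{sc})$. A component is split at every finite place, and at a real place it is split or of real rank two. If $F$ is totally imaginary, the only component is $G$.

**Theorem 4.1.**

1. *Let $\pi$ be an automorphic representation of any $F$-form of $F_4$. There is an automorphic representation $\Pi$ of a component of $KG$ such that, for almost all $v$, the Satake parameter of $\Pi_v$ is the image of that of $\pi_v$.*
2. *The same holds for cuspidal representations of $GSpin_9$ whose lift to $GL_8$ is cuspidal, with respect to $GSp_8\to PSp_8\subset\hat G$. It also holds for all automorphic representations of the twisted endoscopic groups whose duals have type $B_3A_1$ or $A_3A_1$.*

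The arguments of [Art13, §3.5], [Shi24] and [GST] write each stable term of a twisted trace formula as a trace minus endoscopic terms. They then remove the endoscopic terms by means of lifts that are already known. For $F_4$ this breaks down. Its subgroups of types $A_2A_2$ and $C_3A_1$ lie in no proper Levi subgroup of $\hat G$, and to my knowledge no general lift from them is available.

We therefore keep these two terms. The first cancels exactly. The second is bounded by the discrete spectrum of $Spin_9$, which also enters the twisted formula. The comparison uses a linear form built from formal degrees, which is positive on representations and vanishes on unstable elliptic characters. Its positivity rests on Arthur's device of the largest Langlands exponent.

The main inputs are the stable twisted trace formula [MW16], unconditional by [HD26], and the results on classical groups stated in §3.4. If $F$ has a real place, we do not prove that $\Pi$ can be taken on the split component.

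Part 1 contains the proof of Theorem 4.1. In Part 2 we deduce the meromorphic continuation of the standard $L$-function of every $\pi$, twisted by $GL_1$ or $GL_2$. We do not obtain its functional equation.

# Part 1. The Lift

## 2. Definitions and Notations

### 2.1. Families of Satake Parameters

Let $X$ be a split reductive $F$-group. The K-group $KX$ is the disjoint union of the twists of $X$ by the image of $H^1(F,X_{sc})$.

A *family* in $\hat X$ is a collection $c=(c_v)$ of semisimple classes, given for almost all $v$. It is *automorphic* if it belongs to an automorphic representation of the split group $X(\mathbb A)$. It *comes from* $\hat Y\to\hat X$ if it is the image of an automorphic family in $\hat Y$. We use three standard facts.

- **(F1)** A family coming from a Levi subgroup is automorphic. Every automorphic family comes from a cuspidal representation of a Levi subgroup [Lan79].
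- **(F2)** If $\hat X$ is the quotient of $\hat Y$ by a central torus, the automorphic families in $\hat X$ are exactly those coming from $\hat Y$ [HS12, Chapter 4].
- **(F3)** If $\hat X$ is normal in $\hat Y$ and the quotient is a torus, a family in $\hat X$ is automorphic if and only if its image in $\hat Y$ is.

A *descendant* of $\hat X$ is a group obtained from $\hat X$ by passing zero or more times to the connected centralizer of a semisimple element. Examples are the Levi subgroups and the duals of split endoscopic groups.

### 2.2. Some Subgroups of $E_6$

Put $\hat H=\hat G^\theta$ and $Spin_{m,n}=(Spin_m\times Spin_n)/\mu_2\subset Spin_{m+n}$. The group $\hat G$ contains $Spin_{10}$ as the derived group of a Levi subgroup. We choose it so that $\theta$ acts on it by an outer involution with fixed group $Spin_9$. The group $\hat G$ also contains
$$\hat R=(SL_6\times SL_2)/\mu_2=\{(g,h)\in GL_6\times GL_2:\det g=(\det h)^3\}/GL_1 .$$

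Since $\hat G$ is simply connected, the semisimple elements of $\hat G\theta$ have connected centralizers. Hence all twisted endoscopic groups of $G\rtimes\theta$ are split, locally and globally. By [Kac90, Chapter 8] there are five elliptic ones, one for each node of the diagram $E_6^{(2)}$:

| $\hat H$ | $\hat A$ | $\hat B$ | $\hat C$ | $\hat D$ |
|---|---|---|---|---|
| $F_4$ | $(SL_3\times SL_3)/\mu_3$ | $Spin_{7,3}$ | $PSp_8$ | $(SO_6\times SL_2)/\mu_2\subset\hat R$ |

The group $\hat A$ is the centralizer of $s\theta$ with $s\in\hat H$ of order three, so it is also the centralizer of $s$ in $\hat H$. The group $\hat C$ is the centralizer of $s\theta$ with $s\in\hat H$ of order two, and
$$\hat J:=\hat H\cap\hat C=(Sp_6\times SL_2)/\mu_2\subset\hat R .$$
The proper split elliptic endoscopic data that we need have the following dual groups, each occurring once.

- For $H$: the groups $\hat A$, $\hat J$, $Spin_9$ and $Spin_{6,3}$.
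- For $C$: the groups $\hat J$ and $(Sp_4\times Sp_4)/\mu_2=Spin_{5,5}$.
- For $J$: the descendant $(Sp_4\times SL_2\times SL_2)/\mu_2$ of $Spin_{5,5}$.
- For $D$: none.

Call a Levi subgroup of $\hat A$ or $\hat J$ *shared* if it is also a Levi subgroup of $\hat H$.

**Lemma 2.1.**

1. *Every proper Levi subgroup of $\hat A$ is shared.*
2. *A Levi subgroup of $\hat J$ is shared if and only if it is a Levi subgroup of $\hat C$. This holds if and only if it is conjugate into $(Sp_6\times GL_1)/\mu_2$ or $(GL_3\times SL_2)/\mu_2$.*
3. *The Levi subgroups of $\hat R$ of types $A_5$, $A_4A_1$ and $A_2A_2A_1$ are Levi subgroups of $\hat G$. The remaining maximal one has derived group $Spin_{6,4}$.*
4. *Each maximal Levi subgroup of $\hat H$ or $\hat C$ is conjugate to a proper Levi subgroup of $Spin_9$, $Spin_{5,5}$, $\hat J$ or $\hat D$.*

*Proof.* A Levi subgroup remains one in a larger group of the same rank exactly when its connected center fixes no non-zero vector in the quotient of the Lie algebras. Writing modules by their dimensions, the quotients are
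$$\hat{\mathfrak h}/\hat{\mathfrak a}=(3\otimes6)\oplus(3\otimes6)^\vee,\quad \hat{\mathfrak h}/\hat{\mathfrak j}=14'\otimes2,\quad \hat{\mathfrak c}/\hat{\mathfrak j}=6\otimes2,\quad \hat{\mathfrak g}/\hat{\mathfrak r}=\wedge^3 6\otimes 2 .$$
In the first of these, $6$ is a symmetric square. The weights of $14'$ are $\pm e_i$ and $\pm e_1\pm e_2\pm e_3$. Parts (1)–(3) follow by reading off the weights.

For (4), the Levi subgroups $GSpin_7$ and $GL_3\cdot Spin_3$ of $\hat H$ belong to $Spin_9$, and the other two belong to $\hat J$. In $\hat C$, the images of $GL_1\times Sp_6$ and $GL_3\times SL_2$ belong to $\hat J$, and that of $GL_2\times Sp_4$ belongs to $Spin_{5,5}$. The last one, $GL_4/\mu_2\cong GSO_6$, is obtained by deleting both the node of $\hat C$ and the node of $\hat D$, so it belongs to $\hat D$. ∎

## 3. Background Theory on Endoscopy and the Trace Formula

In this section $X$ is split and $\tilde X=X\rtimes\vartheta$, where $\vartheta$ is a pinned automorphism, possibly trivial. Transfer factors have the Whittaker normalization. The $L$-embedding of a split datum is the inclusion of dual groups.

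### 3.1. Local Transfer

Fix a place $v$. Virtual characters are taken on K-groups, and $\operatorname{Tran}$ denotes spectral transfer. A stable virtual character is determined by its restriction to the split component.

A *type* is an equivalence class of pairs $(\tilde M,M')$, where $\tilde M$ is a Levi subspace of $\tilde X$ and $M'$ is an elliptic endoscopic datum for $\tilde M$. Let $SD_{ell}(M')$ be the span of the unramified twists of the stable elliptic tempered characters of $M'(F_v)$. Transfer followed by induction gives an isomorphism
$$\bigoplus_{(\tilde M,M')}SD_{ell}(M')_{\operatorname{Aut}(\tilde M,M')}\ \xrightarrow{\ \sim\ }\ \{\text{virtual characters of }K\tilde X(F_v)\}.\tag{3.1}$$
Transfer commutes with induction. For a fixed $\tilde M$, the tempered parts of distinct summands are orthogonal for the elliptic pairing. See [Art96] and [MW16, IV and XI], and see [GST, §§1.3–1.4] for the normalizations.

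### 3.2. A Positive Linear Form

Let $\mathcal R$ be the ring of finite sums $\sum a_xt^x$ with $a_x\in\mathbb C$ and $x\in\mathbb R_{\ge0}$. Call an element *positive* if its leading coefficient is a positive real number. Exponents of Levi subgroups are measured by one Weyl-invariant Euclidean norm, taken from the ambient dual group.

Let $\sigma$ be a discrete series representation of a Levi subgroup $M$. We define a number $d(\sigma)\geq 0$.

- For $v\mid\infty$, let $d(\sigma)^{-1}$ be the size of the $L$-packet of $\sigma$ on $KM$.
- For $v\nmid\infty$, fix a large number $r$. Put $d(\sigma)=\deg(\sigma)/\deg(St_M)$ if $\sigma$ has depth at most $r$, and $d(\sigma)=0$ otherwise.

The virtual characters of $KX(F_v)$ have a basis $\operatorname{Ind}_M^X(\tau\otimes e^\nu)$, where $\tau$ is an elliptic tempered character of [Art93] and $\nu$ is real. Put $d(\tau)=0$ if $\tau$ is not a discrete series character, and define
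$$\Lambda_X\big(\operatorname{Ind}_M^X(\tau\otimes e^\nu)\big)=d(\tau)\,t^{|\nu|^2}.$$
For a set $\mathcal L$ of classes of Levi subgroups, let $\Lambda_X^{\mathcal L}$ be the same form with the terms $M\notin\mathcal L$ replaced by zero.

**Lemma 3.1.** *Let $r$ be sufficiently large.*

1. *If $\pi$ is irreducible, then $\Lambda_X(\pi)>0$, unless $v$ is finite and $\pi$ has depth greater than $r$. In that case $\Lambda_X(\pi)=0$.*
2. *Let $Y$ be a stable virtual character of a split elliptic endoscopic group $X'$ of $X$. Then $\Lambda_X(\operatorname{Tran}Y)=\Lambda^{\mathcal L}_{X'}(Y)$, where $\mathcal L$ consists of the Levi subgroups of $\hat X'$ that are Levi subgroups of $\hat X$.*
3. *Suppose that all endoscopic data of $\tilde X$ are split. For each elliptic datum $X'$, let $\mathcal L(X')$ consist either of all its Levi subgroups or of all the proper ones. Then there is a linear form $\tilde\Lambda$ with $\tilde\Lambda(\operatorname{Tran}Y)=\Lambda_{X'}^{\mathcal L(X')}(Y)$ for every $X'$ and every stable $Y$.*

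*Proof.* (1) Let $\pi_0\subset\operatorname{Ind}\sigma$ be tempered, attached to a projective representation $\rho$ of the $R$-group $R_\sigma$. In the expansion of $\pi_0$, the character $\operatorname{Ind}\sigma$ has coefficient $\dim\rho/|R_\sigma|$. The other terms are induced from non-discrete elliptic characters.

An arbitrary $\pi$ equals its standard module $\operatorname{Ind}(\pi_0\otimes e^\nu)$ plus a combination of standard modules with exponents of smaller norm. All of these have the same depth. The leading term of $\Lambda_X(\pi)$ is therefore $d(\sigma)\dim\rho\,|R_\sigma|^{-1}t^{|\nu|^2}$.

(2) By §3.1 it is enough to show that $d$ vanishes on an elliptic tempered character $Z$ of $M$ transferred from a proper elliptic datum.

For $v\mid\infty$, Shelstad's character identities show that the coefficients of such a transfer along a discrete packet are given by non-trivial characters. They sum to zero.

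For $v\nmid\infty$, let $f$ be a pseudo-coefficient of $Z$. Its stable orbital integrals vanish, by orthogonality. The depth $r$ Bernstein projector $E_r$ is a stable distribution whenever $M$ admits an $r$-logarithm [BKV16]. In characteristic zero the usual logarithm is one for large $r$. The Plancherel formula gives
$$0=E_r(f)=\sum_{\operatorname{depth}\sigma\le r}\deg(\sigma)\operatorname{tr}\sigma(f)=\deg(St_M)\,\overline{d(Z)}.$$

(3) Define $\tilde\Lambda$ on each summand of (3.1) by $\tau\otimes e^\nu\mapsto d(\tau)t^{|\nu|^2}$, and by zero on the omitted types $(\tilde X,X')$. An equivalence of split data is conjugation by an element of $\hat X$, which commutes with the Weil group. It therefore acts by an isomorphism of the groups $M'$, with no twist by a character. Such an isomorphism preserves $d$ and the norm, so $\tilde\Lambda$ is well defined. The formula follows because transfer commutes with induction. ∎

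For a finite set $S$ of places we use the same symbols for the products of the local forms. For $X=A$ or $J$, we write $\Lambda^\flat_X$ when $\mathcal L$ is the set of shared Levi subgroups.

### 3.3. The Stable Trace Formula

Let $S$ be a large finite set of places. It contains the places above $2$ and $\infty$, and its finite places generate the narrow class group. Thus a non-trivial abelian extension unramified outside $S$ fails to split completely at some finite place of $S$. Test functions are spherical outside $S$.

Fix a family $c$ in $\hat X$, an infinitesimal character $\mu$, and a unitary character of the connected center. Let $I_c^{\tilde X}$ be the corresponding part of the discrete part of the trace formula for $K\tilde X$. On an endoscopic group, the subscript $c$ means the sum over all families and infinitesimal characters mapping to $c$ and $\mu$. By [MW16, X.8] and [HD26],
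$$I_c^{\tilde X}=\sum_{X'\text{ elliptic}}\iota(\tilde X,X')\operatorname{Tran}S_c^{X'},\qquad \iota(\tilde X,X')>0.\tag{3.2}$$
Only data unramified outside $S$ contribute.

We regard all terms as sums of characters over $F_S$, with finitely many terms of each level. By the trace Paley–Wiener theorem, (3.2) holds coefficient by coefficient. The forms of §3.2 involve finitely many Bernstein components, so they may be applied to it.

For $X=H$ we have $\iota(H,X')=|Z(\hat X')|^{-1}$. For $G\rtimes\theta$ the same formula holds up to a factor independent of $X'$, because centralizers are connected and $Z(\hat G)=(1-\theta)Z(\hat G)$. Also $\iota(C,J)=\frac12$.

Now let $\vartheta=1$. Under conjugation by $X_{ad}(F_v)$, a transfer from $X'$ transforms by a character [MW16, I.2.7]. For finite $v$ this character is trivial exactly when the datum is split at $v$. Let $\bar I_c^X$ be the average of $I^X_c$ under these conjugations at the finite places of $S$. By the choice of $S$,
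$$\bar I_c^X=S_c^X+\sum_{X'\ne X\text{ split}}\iota(X,X')\operatorname{Tran}S_c^{X'}.\tag{3.3}$$
The forms $\Lambda_X^{\mathcal L}$ take the same value on $I_c^X$ and $\bar I_c^X$.

**Lemma 3.2.**

1. *If $c$ comes from no descendant of a proper Levi subgroup of $\hat X$, then $I_c^X$ is the character of the $c$-part of the cuspidal spectrum of $KX$.*
2. *If $c$ comes from no descendant of $\hat X$, then $S_c^X=0$, and $c$ belongs to no automorphic representation of a component of $KX$.*

*Proof.* We use induction on $\dim X$. Part (2) for proper Levi subgroups removes the residual and induced terms of $I_c^X$, which gives (1).

In (2), induction reduces (3.3) to $\bar I_c^X=S_c^X$. The left side vanishes on the split component and the right side is stable, so both vanish. This holds for all $S$, $\mu$ and all central twists of $c$, and the claim follows from (1). ∎

### 3.4. Results on Classical Groups

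All groups in this subsection are split, and $N$ is even. We consider representations or parameters $\phi$ of $GL_N$ with $\phi\cong\phi^\vee\otimes\omega$ and determinant $\omega^{N/2}$. The words self-dual, symplectic and orthogonal refer to the multiplier $\omega$.

We write $\theta_\phi$ for the Whittaker-normalized twisted standard character of $(\phi,\omega)$ on $GL_N\times GL_1$. The *core* of a local parameter is the sum of its self-dual irreducible constituents of odd multiplicity.

**(C1)** [CFK24] Every automorphic representation of $GSpin_N$ or $GSpin_{N+1}$ has a weak lift to an isobaric representation of $GL_N$.

**(C2)** [HuS16] A sum of distinct unitary cuspidal representations of symplectic type is the lift of a cuspidal representation of $GSpin_{N+1}$ with central character $\omega$. The same holds for orthogonal type and $GSpin_N$.

**(C3)** [Xu25] Endoscopic transfer to $GSO_{2n}$ holds for generic parameters whose simple constituents are of orthogonal type. We use it in the following form. A pair of cuspidal representations of $GSO_{2k}$ and $GSO_4$, with $k=2$ or $3$, gives a family in $GSpin_{2k+4}(\mathbb C)$ that agrees with an automorphic family, up to the outer automorphism at each place.

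**(C4)** [Mœ14], [Mez16] Locally, the stable virtual characters of $GSpin_{N+1}$ with central character $\omega$ have a basis $\Theta_\psi$ of standard characters, indexed by the symplectic parameters $\psi$. The stable characters of $GSpin_N$ invariant under the outer automorphism have such a basis indexed by the orthogonal parameters. These bases have the following properties.

- $\Theta_\psi$ is induced from a stable sum of essentially discrete series representations of a Levi subgroup, whose $GSpin$ factor carries the core of $\psi$.
- $\operatorname{Tran}\Theta_\psi$ is a non-zero multiple of $\theta_\psi$.
- If the core is zero, the representation induced from the general linear factors transfers exactly to $\theta_\psi$.
- Each irreducible representation has an extended cuspidal support on $GL_N$, and the constituents of $\Theta_\psi$ have that of $\psi$. For $v\mid\infty$ this means the infinitesimal character.

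**(C5)** [Art13, Chapter 4], [GT19] Let $\phi$ be a sum of $k$ distinct self-dual unitary cuspidal representations. The $\phi$-part of (3.2) for twisted $GL_N\times GL_1$ is
$$2^{1-k}\theta_\phi=\operatorname{Tran}S_\phi^{GSpin_{N+1}}+\tfrac12\operatorname{Tran}S_\phi^{GSpin_N}+\cdots.$$
The omitted terms come from products of $GSpin_{2a}$ and $GSpin_{N-2a+1}$ with $2\le a<N/2$. Non-split data are excluded by the determinant of $\phi$.

## 4. The Lift from $F_4$ to $E_6$

**Theorem 4.1.** *Let $c$ be the image in $\hat G$ of the family of one of the following:*

1. *an automorphic representation of an $F$-form of $F_4$;*
2. *an automorphic representation of $B$ or $D$, or a cuspidal representation of $GSpin_9$ with cuspidal lift to $GL_8$.*

*Then $c$ belongs to an automorphic representation of a component of $KG$.*

The proof uses two statements about classical groups, Propositions 5.1 and 5.2, which are postponed to the next section.

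In every case $c$ lies in the centralizer of an element of $\hat G\theta$, so each class $c_v$ is $\theta$-invariant. We argue by contradiction, and assume:

$(*)$ *The family $c$ belongs to no automorphic representation of a component of $KG$.*

### 4.1. The Terms That Vanish

**Lemma 4.2.** *Assume $(*)$.*

1. *The family $c$ comes from no descendant of $Spin_9$, $Spin_{7,3}$ or $Spin_{5,5}$, and it does not come from $Spin_{6,4}$.*
2. *Suppose that $c$ is given through $\hat R$ by isobaric representations $\phi_6$ of $GL_6$ and $\phi_2$ of $GL_2$, with central characters $\omega^3$ and $\omega$. Then $\phi_2$ is cuspidal, and all cuspidal constituents of $\phi_6$ have even rank. None of them has rank two and central character $\omega$.*
3. *The family $c$ comes from no descendant of a proper Levi subgroup of $\hat H$, $\hat C$, $\hat J$ or $\hat D$.*

*Proof.* (1) By (F1) and (F3), $c$ does not come from $Spin_{10}$. Now apply Proposition 5.1. The ambiguity in that proposition is an application of $\theta$ at some places, and this does not change $c$.

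(2) If $\phi_2$ is not cuspidal, or $\phi_6$ has a constituent of odd rank, then $c$ comes from a Levi subgroup of $\hat G$ by Lemma 2.1(3). This contradicts $(*)$. If $\phi_6$ has a constituent of rank two with central character $\omega$, then $c$ comes from $(SL_4\times SL_2\times SL_2)/\mu_2=Spin_{6,4}$. This contradicts (1).

(3) Suppose that $c$ comes from a descendant of a proper Levi subgroup of $\hat J$ or $\hat D$. By (F2) and (C1) it is given by a pair $(\phi_6,\phi_2)$. Each maximal Levi subgroup leads to a contradiction with (2):

- The torus of $SL_2$ makes $\phi_2$ non-cuspidal.
- A factor $GL_1$ or $GL_3$ in $Sp_6$ or $SO_6$ gives a constituent of odd rank.
- The subgroup $GL_2\times SL_2\subset Sp_6$ gives a summand of rank two with central character $\omega$.

The cases of $\hat H$ and $\hat C$ now follow from (1) and Lemma 2.1(4). ∎

### 4.2. Comparison of Three Trace Formulas

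*Proof of Theorem 4.1.* Lemma 4.2(1) settles the case of $B$.

By Lemmas 4.2 and 3.2, the distributions $I_c^H$, $I_c^C$, $I_c^J$ and $I_c^D$ are characters of cuspidal spectra. The same lemmas show that the stable terms of all descendants of $Spin_9$, $Spin_{7,3}$ and $Spin_{5,5}$ vanish. By (3.3) and the list in §2.2,
$$S_c^B=0,\qquad S_c^J=\bar I_c^J,\qquad S_c^D=\bar I_c^D .$$

The distribution $I_c^{G\rtimes\theta}$ is a combination of twisted traces on representations induced from discrete automorphic representations. It vanishes by $(*)$. Apply to (3.2) the form $\tilde\Lambda$ of Lemma 3.1(3), omitting only the type $(G\rtimes\theta,A)$. By Lemma 2.1(1), the resulting form on $A$ is $\Lambda_A^\flat$. With some $\iota>0$ we get
$$0=\Lambda_H(S_c^H)+\tfrac13\Lambda_A^\flat(S_c^A)+\Lambda_C(S_c^C)+\iota\,\Lambda_D(I_c^D).\tag{4.1}$$
Next apply Lemma 3.1(2) to (3.3) for $H$ and for $C$:
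$$\Lambda_H(I_c^H)=\Lambda_H(S_c^H)+\tfrac13\Lambda_A^\flat(S_c^A)+\tfrac12\Lambda_J^\flat(I_c^J),\tag{4.2}$$
$$\Lambda_C(I_c^C)=\Lambda_C(S_c^C)+\tfrac12\Lambda_J^\flat(I_c^J).\tag{4.3}$$
The same form $\Lambda_J^\flat$ appears in both lines, by Lemma 2.1(2). Adding (4.2) and (4.3) and using (4.1) eliminates every stable term:
$$\Lambda_H(I_c^H)+\Big[\Lambda_C(I_c^C)-\Lambda_J^\flat(I_c^J)\Big]+\iota\,\Lambda_D(I_c^D)=0.\tag{4.4}$$
The first and last terms are non-negative by Lemma 3.1(1). The bracket is non-negative by Proposition 5.2.

Suppose that the given representation is on $D$ or on a form of $F_4$. Every such form is a component of $KH$, and the representation is cuspidal by Lemmas 4.2(3) and 3.2(2). Choose $S$ to contain its ramified places, $r$ to exceed its depths, and $\mu$ to be the image of its infinitesimal character. Then the first or last term of (4.4) is positive.

If the given representation is on $GSpin_9$, the bracket is positive by the last assertion of Proposition 5.2. In each case (4.4) is contradicted. ∎

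## 5. Special Cases of Transfer for Classical Groups

### 5.1. Lifts to $GSO_{2n}$

Let $X=GSO_{2n}$, so that $\hat X=GSpin_{2n}$, and let $\vartheta$ be its pinned involution. The dual involution is trivial on the central $GL_1$, and $Spin_{2n}$ is simply connected. Hence all twisted endoscopic data are split. The elliptic ones have dual groups
$$\hat X_{a,b}=(GSpin_{2a+1}\times GSpin_{2b+1})/GL_1,\qquad a+b=n-1 .$$

**Proposition 5.1.** *Let $n\le5$. A family in $\hat X$ coming from a descendant of $\hat X$, or of some $\hat X_{a,b}$, agrees with an automorphic family up to $\vartheta$ at each place.*

*Proof.* A descendant of $\hat X$ is a central product of general linear groups and groups $GSpin_{2k}$ with $k\ge2$. Since $n\le 5$, there are at most two of the latter, and if there are two then their values of $k$ are $(2,2)$ or $(3,2)$. This case follows from (F1), (F2) and (C3).

For the groups $\hat X_{a,b}$ we use induction on $n$, the case $n=1$ being clear. A proper descendant is a central product of general linear groups, even $GSpin$ groups, and one group $\hat X_{a',b'}$ with $a'+b'<a+b$. Lift this last factor by induction, and then apply the first case.

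It remains to treat a family $c'$ coming from $\hat X_{a,b}$ itself. It is $\vartheta$-invariant. Suppose that it is not automorphic. By the previous cases it comes from no descendant of $\hat X$, and from no proper descendant of any elliptic twisted endoscopic group. After a central twist, Lemma 3.2 and (3.2) give
$$0=\sum_{X'}\iota(\tilde X,X')\operatorname{Tran}\bar I_{c'}^{X'},$$
where the $I_{c'}^{X'}$ are cuspidal characters. For suitable $S$ and $\mu$ they are not all zero. Lemma 3.1(1) and (3) give a contradiction. ∎

### 5.2. The Groups $C$ and $J$

**Proposition 5.2.** *Assume $(*)$. Then $\Lambda_C(I_c^C)\ge\Lambda_J^\flat(I_c^J)$. If $c$ comes from a cuspidal representation of $GSpin_9$ with cuspidal lift to $GL_8$, the inequality is strict for suitable $S$, $r$ and $\mu$.*

We first pass to the groups
$$C^+=GSpin_9,\qquad J^+=(GSpin_7\times GL_2)/GL_1 .$$
Let $X$ be $C$ or $J$. Then $X$ is the kernel of a character $\nu$ of $X^+$, and $\nu$ restricts to $z\mapsto z^2$ on the central torus $Z=\mathbb G_m$.

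For each character of $\mu_2(F)\backslash\mu_2(\mathbb A)$ unramified outside $S$, choose an extension to a unitary Hecke character unramified outside $S$. Let $\Omega$ be the finite set of these choices. Put $\mathcal X=\mathcal O_S^\times\backslash F_S^\times/F_S^{\times2}$. Let $\operatorname{Res}$ denote restriction from a component of $KX^+$ to every component of $KX$ mapping to it.

**Lemma 5.3.** *We have*
$$|\mathcal X|\,\Lambda_X^{\mathcal L}(I_c^X)=\sum_{\omega\in\Omega}\Lambda_X^{\mathcal L}\big(\operatorname{Res}I_{\omega,c}^{X^+}\big).$$

*Proof.* By (F2) and Lemma 3.2(1), both sides involve only cusp forms. Let $U$ be the product of the hyperspecial subgroups of $X^+$ outside $S$. By the choice of $S$, the character $\nu$ maps $X^+(F)Z(\mathbb A)\backslash X^+(\mathbb A)/U$ onto $\mathcal X$.

An element of $F^\times$ that is a square at all places of $S$, and has even valuation elsewhere, is a square. It follows that each fiber is a translate, by an element of $X^+(F_S)$, of
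$$X(F)\mu_2(\mathbb A)\backslash X(\mathbb A)/(U\cap X(\mathbb A)).$$
The same holds on the other components. At a real place where the derived group is compact, $\nu$ takes only positive values, which does not change $\mathcal X$.

Thus $\sum_\omega\operatorname{Res}I^{X^+}_{\omega,c}$ is a sum of $|\mathcal X|$ conjugates of $I_c^X$. The form $\Lambda_X^{\mathcal L}$ is invariant under these conjugations. ∎

The next lemma takes the place of an endoscopic classification for $GSpin$ groups.

**Lemma 5.4.** *Let $\phi$ be a generic unitary representation of $GL_N(F_S)$ as in §3.4, and let $0<\kappa\le1$. Suppose that*
$$\kappa\,\theta_\phi=\operatorname{Tran}Y+\operatorname{Tran}Y',$$
*where $Y$ and $Y'$ are stable, locally finite, non-negative combinations of irreducible characters of $GSpin_{N+1}$ and $GSpin_N$. Assume that $Y\ne0$ and that its coefficients are integers.*

*Then $Y'=0$, every $\phi_v$ is symplectic, and $Y$ is a multiple of $\Theta_\phi$. If all the cores of $\phi$ are zero, then $\kappa=1$.*

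*Proof.* We may average $Y'$ under the local outer automorphisms. By (C4), the identity splits according to extended cuspidal support, and each part of $Y$ and $Y'$ is stable and non-negative.

In a non-zero part, choose $\Theta_\psi$ occurring in $Y$ or $Y'$ with exponent of maximal norm. If $\psi$ has a non-zero core at some place, it is not both symplectic and orthogonal there, so it occurs in only one of $Y$ and $Y'$. If all its cores are zero, then by maximality its two coefficients are positive multiples of the multiplicities of Langlands quotients, so both are non-negative. In neither case can $\psi$ cancel, and hence $\psi=\phi$.

We claim that $\phi_v$ has minimal norm among the parameters with its support. For finite $v$, the generic representation $\phi_v$ is a constituent of every standard module with that support, which proves the claim.

For $v\mid\infty$, restrict the parameters to $\mathbb C^\times$ and group the characters $z^a\bar z^b$ by the class of $a$ modulo $\mathbb Z$. Within a class, the exponents $\operatorname{Re}(a+b)/2$ lie in one coset of $\frac12\mathbb Z$ and have a prescribed sum. Those of $\phi_v$ lie in $(-\frac12,\frac12)$, so they take at most two adjacent values. They therefore minimize the sum of squares.

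It follows that only the parameter $\phi$ occurs in $Y$ and $Y'$. Since $Y\ne0$, every $\phi_v$ is symplectic. If some core is non-zero, then $\phi_v$ is not orthogonal there, and $Y'=0$.

If all cores are zero, then $\kappa=y+y'$, where $y$ and $y'\ge0$ are the coefficients of $\theta_\phi$ in $\operatorname{Tran}Y$ and $\operatorname{Tran}Y'$. The tempered inducing representation has a generic constituent of multiplicity one, so $y$ is a multiplicity in $Y$. Hence $y\ge1$, which forces $\kappa=y=1$ and $y'=0$. ∎

By (C1), $I^{J^+}_{\omega,c}$ is a sum of terms
$$Y_{\phi_6,\phi_2}=I_{\phi_6}^{GSpin_7}\otimes\phi_2,$$
where the pairs $(\phi_6,\phi_2)$ satisfy Lemma 4.2(2). To prove an identity for one such pair, we may sum over $\mu$ and enlarge $S$. Taking spherical functions at the added places recovers the original identity.

**Lemma 5.5.** *If $Y_{\phi_6,\phi_2}\ne0$, then $\phi_6$ is cuspidal of symplectic type. Moreover $S_{\phi_6}^{GSpin_6}=0$, and $I_{\phi_6}^{GSpin_7}$ is stable with transfer $\theta_{\phi_6}$.*

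*Proof.* The map $\tau\mapsto\tau^\vee\otimes\omega$ permutes the constituents of $\phi_6$, which have even rank. If $\phi_6$ contained $\tau\boxplus(\tau^\vee\otimes\omega)$, the remaining constituent would have rank two and central character $\omega$. This is excluded by Lemma 4.2(2). So the constituents are distinct and self-dual. Let $k$ be their number.

If $k>1$, the constituents of rank two are orthogonal, because their central character is not $\omega$. A constituent of rank four is then orthogonal too, because its central character is not $\omega^2$.

A contribution from a group with a factor $GSpin_3$ would give a summand of rank two with central character $\omega$. Hence $I_{\phi_6}^{GSpin_7}$ is stable, and (C5) together with (3.3) gives
$$2^{1-k}\theta_{\phi_6}=\operatorname{Tran}I_{\phi_6}^{GSpin_7}+\tfrac12\operatorname{Tran}\bar I_{\phi_6}^{GSpin_6}.$$
Both terms on the right are cuspidal, since a proper Levi subgroup would give a summand $\tau\boxplus(\tau^\vee\otimes\omega)$. By Lemma 5.4, the last term vanishes and every $\phi_{6,v}$ is symplectic.

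Suppose that all constituents were orthogonal. Then every core would be zero, and Lemma 5.4 would give $k=1$. By (C2) the last term would then be non-zero for large $S$, a contradiction. So $\phi_6$ is cuspidal of symplectic type. ∎

*Proof of Proposition 5.2.* Fix a pair with $Y=Y_{\phi_6,\phi_2}\neq0$, and put $\phi=\phi_6\boxplus\phi_2$. Distinct pairs give distinct families in $GSp_8$, and every part of $I^{C^+}_{\omega,c}$ has non-negative value under $\Lambda_C\circ\operatorname{Res}$. By Lemma 5.3 it is enough to prove
$$\Lambda_C\big(\operatorname{Res}I_\phi^{C^+}\big)\ge\Lambda_J^\flat(\operatorname{Res}Y).\tag{5.1}$$

*Case 1: at some $v\in S$, both $\phi_{6,v}$ and $\phi_{2,v}$ have non-zero core.* By Lemma 5.5 and (C4), the character $Y_v$ is induced from essentially discrete series of a Levi subgroup. By Lemma 2.1(2) this subgroup is not shared. The right side of (5.1) is therefore zero.

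*Case 2: at every $v\in S$, one of the two cores is zero.* This condition persists when $S$ is enlarged, since $\phi_2$ is unramified outside $S$. Each $Y_v$ is induced from a stable character of a Levi subgroup common to $J^+$ and $C^+$. Its transfer $Y^C$ to $C^+$ is induced from the same character. Hence $Y^C$ is stable, and induction in stages gives
$$\operatorname{Tran}Y^C=\theta_\phi,\qquad \Lambda_C(\operatorname{Res}Y^C)=\Lambda_J^\flat(\operatorname{Res}Y).\tag{5.2}$$

The representation $\phi$ has no summand of rank four. So, by (C1) and Lemma 3.2, no product of two groups among $GSpin_4$ and $GSpin_5$ contributes at $\phi$. By Lemma 5.5, the product of $GSpin_6$ and $GSpin_3$ does not contribute either. Thus (3.3) and (C5) become
$$I_\phi^{C^+}=S_\phi^{C^+}+\tfrac12Y^C,\qquad \tfrac12\theta_\phi=\operatorname{Tran}S_\phi^{C^+}+\tfrac12\operatorname{Tran}\bar I_\phi^{GSpin_8}.$$
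In particular $I_\phi^{C^+}$ is stable, and by (5.2)
$$\theta_\phi=\operatorname{Tran}I_\phi^{C^+}+\tfrac12\operatorname{Tran}\bar I_\phi^{GSpin_8}.$$
As before, both terms on the right are cuspidal. The first is non-zero for large $S$, by (C2). Lemma 5.4 shows that the second vanishes, so $I_\phi^{C^+}=Y^C$. By (5.2), equality holds in (5.1).

Finally, suppose that $c$ comes from a cuspidal representation of $C^+$ with cuspidal lift. Twist it to be unitary, take $S$ and $r$ large, take $\mu$ to match it, and put its central character in $\Omega$. Its family is not of the form $\phi_6\boxplus\phi_2$, so it makes an additional positive contribution to $\Lambda_C(I_c^C)$. ∎

# Part 2. Applications

## 6. The Twisted Standard $L$-function of a Representation of $F_4$

Let $\mathfrak{st}$ be the 26-dimensional representation of $F_4(\mathbb C)$. Let $\pi$ be an automorphic representation of a form of $F_4$, and let $\tau$ be a cuspidal representation of $GL_1$ or $GL_2$. Put
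$$L^S(s,\pi\times\tau)=\prod_{v\notin S}\det\big(1-q_v^{-s}\,\mathfrak{st}(c(\pi_v))\otimes c(\tau_v)\big)^{-1}.$$

**Theorem 6.1.** *The function $L^S(s,\pi\times\tau)$ has a meromorphic continuation to $\mathbb C$.*

*Proof.* Let $\Pi$ be a lift of $\pi$ to a component $G_z$, as in Theorem 4.1. Both 27-dimensional representations of $\hat G$ restrict to $1\oplus\mathfrak{st}$ on $\hat H$. For either of them, and for $S$ large,
$$L^S(s,\Pi\times\tau)=L^S(s,\tau)\,L^S(s,\pi\times\tau).$$
It is enough to continue the left side, which we do by the method of [Lan71].

Twist the simply connected groups $E_7$ and $E_8$ by the cocycle $z$ with values in $G_{sc}$. The resulting groups have maximal Levi subgroups with central isogenies onto $G_z\times GL_1$ and $G_z\times GL_2$. Pull back $\Pi\otimes\tau$ and consider the standard intertwining operator. It is meromorphic in $s$. If $\Pi$ is not cuspidal, this follows by writing it as a product of rank-one operators on the cuspidal support, each of which depends non-trivially on $s$.

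Put $Q(s)=L^S(s,\Pi\times\tau)$ in the case of $E_7$. In the case of $E_8$ put
$$Q(s)=L^S(s,\Pi\times\tau)\,L^S(2s,\Pi\times\omega_\tau)\,L^S(3s,\tau\otimes\omega_\tau).$$
Let $Q_1(s)$ be obtained from $Q(s)$ by adding $1$ to the argument of each factor. The Gindikin–Karpelevich formula shows that $Q(s)/Q_1(s)$ is meromorphic, since the local operators at $S$ are meromorphic and non-zero.

For $E_7$ this ratio is $L^S(s,\Pi\times\tau)/L^S(s+1,\Pi\times\tau)$, and the continuation follows by moving left one unit at a time. For $E_8$, the second and third factors of $Q$ are now known to be meromorphic, so the same argument applies to the first. ∎
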